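\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem*{Problem}{Problem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{notation}[Theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
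\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{A cone theorem for deformation classes of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety. We show that the decomposition of a curve given by Mori's cone theorem can be realized by deforming a multiple of the curve through effective cycles. If $X$ is Fano, every curve that meets a certain dense open set has a multiple which deforms to a sum of rational curves. If moreover $X$ has Picard number one, any two such curves have multiples in the same connected component of the Chow variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, with canonical class $K$. By Mori's cone theorem \cite{Mo82}, every curve on $X$ is numerically equivalent to the sum of a non-negative combination of rational curves and a limit of effective classes on which $K$ is non-negative. In positive characteristic, the rational curves are found by deforming a multiple of a curve until it breaks. This paper asks whether such deformations exist over $\bC$.

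\begin{Problem}
Given a curve $\Gamma\subset X$, can the decomposition in the cone theorem be realized by deforming a multiple of $\Gamma$ through effective cycles? If $X$ is Fano, does some multiple of $\Gamma$ deform to a sum of rational curves?
\end{Problem}

We answer the first question affirmatively for all curves, with an arbitrarily small error in place of the limit. We answer the second affirmatively for all curves not contained in a certain proper closed subset of $X$.

The difficulty lies in curves of large genus. A map $C\to X$ from a curve of genus $g$ is guaranteed to move with one point fixed only when $-K\cdot C>ng$. Mori \cite{Mo79} achieves this inequality by reducing modulo $p$ and composing with Frobenius. The rational curves so obtained can be taken of bounded degree, and hence they exist in characteristic zero as well. The deformations that produce them have degrees that grow with $p$, so this argument does not lift them.

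\subsection{Main results}

A \emph{curve} is irreducible and reduced. A \emph{cycle} is a linear combination of curves with non-negative rational coefficients.

\begin{Definition}[$\bQ$-deformation equivalence]\label{def:equiv}
Two cycles $Z,Z'$ on $X$ are \emph{$\bQ$-deformation equivalent}, written $Z\approx Z'$, if for some integer $m\ge1$ the cycles $mZ$ and $mZ'$ have integer coefficients and lie in the same connected component of the Chow variety of $X$.
\end{Definition}

This relation implies algebraic equivalence with $\bQ$-coefficients. Unlike algebraic equivalence, it does not allow auxiliary curves to be added and later subtracted.

\begin{theoremalph}[see Theorem \ref{thm:A}, Cone theorem for deformation classes]\label{intro:A}
For every cycle $Z$ and every $\varepsilon>0$, we have
\[
Z\approx\sum a_iR_i+\sum w_j\Gamma_j,\qquad a_i,w_j\in\bQ_{\ge0},
\]
where the $R_i$ are rational curves with $0<-K\cdot R_i\le n+1$, and the $\Gamma_j$ are curves with $\sum w_j\max\{0,-K\cdot\Gamma_j\}<\varepsilon$.
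\end{theoremalph}

For curves that meet a suitable open set, the process leading to Theorem \ref{intro:A} can be brought to an end.

\begin{theoremalph}[see Theorem \ref{thm:B}]\label{intro:B}
Let $H$ be ample and let $\varepsilon>0$. There are a dense open set $U\subset X$ and finitely many rational curves $R_i$ with $0<-K\cdot R_i\le n+1$, such that every curve $\Gamma$ meeting $U$ satisfies
\[
\Gamma\approx\sum a_iR_i+W
\]
for some $a_i\in\bQ_{\ge0}$ and some cycle $W$ with $(K+\varepsilon H)\cdot W\ge0$. In particular, if $X$ is Fano and $\varepsilon$ is small, then $W=0$.
\end{theoremalph}

\begin{theoremalph}[see Theorem \ref{thm:C}]\label{intro:C}
If $X$ is Fano, there is a dense open set $U\subset X$ with the following property. Let $Z,Z'$ be numerically equivalent cycles, all of whose components meet $U$. If $D\cdot Z>0$ for every nonzero effective divisor $D$, then $Z\approx Z'$.
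\end{theoremalph}

\begin{Example}
Let $X$ be Fano of Picard number one, such as a smooth hypersurface of degree at most $n+1$ in $\bP^{n+1}$ with $n\ge3$. The positivity hypothesis of Theorem \ref{intro:C} holds for every curve. So any curve meeting $U$, whatever its genus and its normal sheaf, has a multiple that deforms to a multiple of a rational curve. It also has a multiple that deforms to a multiple of a complete intersection curve.
\end{Example}

\begin{Example}
Blow up ten points on a smooth plane cubic, and let $\Gamma$ be the strict transform of the cubic. Then $\Gamma$ is linearly equivalent to an integral combination of rational curves. However $\Gamma^2=-1$, so $\Gamma\approx Z$ forces $Z=\Gamma$. Here $K\cdot\Gamma=1$. Thus the second sum in Theorem \ref{intro:A} is needed even on rational varieties.
\end{Example}

\subsection{Strategy of the proof}

The main step (Theorem \ref{thm:break}) splits off a definite proportion of a $K$-negative curve $\Gamma$ as a multiple of a rational curve. It takes place in characteristic zero.

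Let $B$ be a finite cover of $\Gamma$ and let $M$ be a line bundle on $B$. We consider maps to $X$ from the $k$-th infinitesimal neighborhood of the zero section of $M$. A degree computation on the bundle of $k$-jets shows that, for suitable $B$, there is a non-trivial such map with $\deg M/\deg(B/\Gamma)$ at least of order $(-K\cdot\Gamma)(\log k)/k$. Because of the factor $\log k$, this map has a Pad\'e approximant whose degree is much smaller than $k$. The approximant therefore satisfies the equations of $X$ exactly, and it gives a ruled surface mapping to $X$. On this surface we find a divisor of positive self-intersection that maps to a multiple of $\Gamma$. Moving this divisor breaks $\Gamma$.

Iterating this step gives Theorem \ref{intro:A}. For Theorems \ref{intro:B} and \ref{intro:C}, the issue is the case where the degree of the unbroken part tends to zero. We show that the points of $\Gamma$ are then connected by chains of the rational curves already split off. These chains absorb the unbroken part once it is small enough.

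\subsection{Relations to previous work}

The closest earlier results are the bend-and-break theorems of Mori \cite{Mo79,Mo82} and Miyaoka--Mori \cite{MM86}; see \cite{Ko96,KM98}. The existence of the rational curves in our theorems, and the numerical cone theorem, are due to Mori. What is added here is that in characteristic zero the decomposition is reached by a deformation of the given curve.

For homogeneous spaces, connectedness of spaces of curves is known without passing to multiples \cite{KP01}. On a rationally connected variety, Tian and Zong \cite{TZ14}, building on \cite{GHS03}, show that every curve is rationally equivalent to an integral combination of rational curves. Koll\'ar and Tian \cite{KT} compare algebraic equivalence with deformation equivalence of stable maps. These works attach auxiliary curves to make deformations unobstructed, which Definition \ref{def:equiv} does not permit.

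The logarithmic factor in degrees of jet bundles goes back to Green and Griffiths \cite{GG80}, and it is central in the work of Demailly \cite{De11}. They use it to construct jet differentials when $K$ is positive. Lemma \ref{lem:slope} is a function field form of Zhang's inequality on successive minima \cite{Zh95} and of the absolute Siegel lemma \cite{RT96}; for vector bundles, compare \cite{CF90}. The principle that sufficiently positive formal germs are algebraic is due to Hartshorne \cite{Ha70}, Bost \cite{Bo01} and Bogomolov--McQuillan \cite{BM16}. We need a version of it for germs of finite order.

\subsection{Future directions}

We do not know whether Theorem \ref{intro:B} holds with $U=X$. For curves in $X\setminus U$ we prove only Theorem \ref{intro:A}. The open set enters through Theorem \ref{thm:quotient}, since chains of rational curves starting at a special point need not sweep out a closed set. We also give no bound for the multiple $m$ in Definition \ref{def:equiv}.

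\subsection*{Structure of the paper}

Section \ref{sec:review} collects known facts about cycles and jets. Section \ref{sec:break} shows how to break a $K$-negative curve. Section \ref{sec:cone} deduces Theorems \ref{intro:A}, \ref{intro:B} and \ref{intro:C}.

\subsection*{Conventions}

We fix an embedding $X\subset\bP^r$ with hyperplane class $H$, and write $\deg Z=H\cdot Z$. This loses no generality in Theorem \ref{intro:B}, since $H$ and $\varepsilon$ can be rescaled. We fix $q\ge2$ such that $X$ is the common zero locus of forms of degree $q$. A cycle has \emph{genus zero} if all its components are rational curves; this includes the cycle $0$. We write $Z\preceq Z'$ if $Z+W\approx Z'$ for some cycle $W$. The slope of a vector bundle $V$ on a smooth projective curve is $\mu(V)=\deg V/\operatorname{rank}V$.

\section{Review of cycles and jets}\label{sec:review}

We recall standard properties of deformation equivalence in \S\ref{sub:def}, of chains of rational curves in \S\ref{sub:chains}, and of jets in \S\ref{sub:jets}.

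\subsection*{Notation for this section}
\begin{center}
\begin{tabular}{rl}
$T_i$, $\tau_i$, $\tau_I$ & Families of genus zero cycles and their members (Notation \ref{not:types}).\\
$\theta_I:X_I\to Y_I$ & Quotient by chains of these cycles (Theorem \ref{thm:quotient}).\\
$\cJ=\bigoplus\cJ_m$ & Algebra of functions on $k$-jets in $X$ (Proposition \ref{prop:jets}).
\end{tabular}
\end{center}

\subsection{Deformation equivalence}\label{sub:def}

A \emph{family} over a smooth connected curve $T$ is an effective $2$-cycle $\cZ$ on $X\times T$ with integer coefficients, all of whose components dominate $T$. Two points of the Chow variety lie in the same connected component exactly when they are joined by finitely many families \cite[\S I.3]{Ko96}.

\begin{Lemma}\label{lem:formal}
\begin{enumerate}[\normalfont(i)]
\item The relation $\approx$ is an equivalence relation. It is compatible with sums and positive rational multiples, and it preserves intersection numbers with divisors.
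\item Let $\varphi:S\to X$ be a morphism from a smooth projective surface. Let $D,D'$ be effective $\bQ$-divisors on $S$ which are $\bQ$-linearly equivalent, or are two fibres of a surjection onto a smooth curve. Then $\varphi_*D\approx\varphi_*D'$.
\item If a positive multiple of $Z-Z'$ is algebraically trivial, then $Z+E\approx Z'+E$ for some cycle $E$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (i), note that a family can be multiplied by a positive integer and added to a constant family. Part (ii) holds because taking fibres commutes with proper pushforward \cite[\S10.1]{Fu98}. In (iii), by definition we have $m(Z-Z')=\sum_j(\cZ^j_{s_j}-\cZ^j_{t_j})$ for finitely many families $\cZ^j$. Take $E=\frac1m\sum_j\cZ^j_{t_j}$.
\end{proof}

\begin{Proposition}[Mori]\label{prop:mori}
Every cycle of genus zero is $\bQ$-deformation equivalent to a cycle whose components are rational curves $R$ with $-K\cdot R\le n+1$.
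\end{Proposition}
\begin{proof}
A rational curve with $-K\cdot R>n+1$ moves with two points fixed. The completed family has a reducible or non-reduced fibre with rational components; see \cite{Mo79} or the proof of \cite[Lemma 1.9]{KM98}. Now use induction on $\deg R$.
\end{proof}

\begin{Proposition}[Bloch--Srinivas]\label{prop:BS}
If $X$ is Fano and $Z,Z'$ are numerically equivalent, then a positive multiple of $Z-Z'$ is algebraically trivial.
\end{Proposition}
\begin{proof}
The variety $X$ is rationally connected \cite{Ca92,KMM92}. By \cite[Proposition 1]{BS83}, its diagonal is rationally equivalent, with $\bQ$-coefficients, to $X\times\{x\}+(j\times\mathrm{id})_*\Theta$. Here $j:\widetilde D\to X$ is a resolution of a divisor and $\Theta$ is a correspondence from $\widetilde D$ to $X$. Hence $Z-Z'=\Theta_*j^*(Z-Z')$ in the rational Chow group. The zero-cycle $j^*(Z-Z')$ has degree zero on each component of $\widetilde D$, so it is algebraically trivial.
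\end{proof}

\subsection{Chains of rational curves}\label{sub:chains}

\begin{notation}\label{not:types}
Fix $N\ge1$. The nonzero connected genus zero cycles with integer coefficients and degree at most $N$ form a projective subset of the Chow variety \cite[\S II.2]{Ko96}. Denote its connected components by $T_1,\dots,T_l$, and choose $\tau_i\in T_i$. For $I\subset\{1,\dots,l\}$, put $\tau_I=\sum_{i\in I}\tau_i$. An \emph{$I$-cycle} is a member of $\bigcup_{i\in I}T_i$. Two points of $X$ are \emph{$I$-equivalent} if they are equal or are joined by a connected chain of $I$-cycles.
\end{notation}

\begin{Theorem}[{\cite{Ca81}, \cite[Theorem IV.4.16]{Ko96}}]\label{thm:quotient}
For each $I$, there are a dense open set $X_I\subset X$ and a proper surjective morphism $\theta_I:X_I\to Y_I$ onto a variety, each of whose fibres is a full $I$-equivalence class. Any two points of a fibre are joined by a chain of at most $2^n$ $I$-cycles.
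\end{Theorem}

After shrinking $Y_I$, we may assume that it is quasi-projective.

\subsection{Jets}\label{sub:jets}

Fix $k\ge1$. The scheme of morphisms $\Spec\bC[w]/(w^{k+1})\to X$ is $\Spec_X\cJ$, where $\cJ=\bigoplus_{m\ge0}\cJ_m$ is graded by rescaling $w$. The universal jet is a ring homomorphism
\[
\cO_X\to\cJ[w]/(w^{k+1}),\qquad z\mapsto\sum_{j=0}^kz^{(j)}w^j,\qquad z^{(0)}=z,\quad z^{(j)}\in\cJ_j.
\]

\begin{Proposition}[{\cite{GG80}; see also \cite{De11}}]\label{prop:jets}
If $z_1,\dots,z_n$ are \'etale coordinates on an open set, then on that set $\cJ$ is the polynomial algebra over $\cO_X$ in the $z_i^{(j)}$, for $1\le i\le n$ and $1\le j\le k$. The bundle $\cJ_m$ has a filtration by subbundles with graded pieces
\[
\Sym^{l_1}\Omega_X\otimes\dots\otimes\Sym^{l_k}\Omega_X,\qquad l_1+2l_2+\dots+kl_k=m.
\]
\end{Proposition}

\section{Breaking a $K$-negative curve}\label{sec:break}

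In \S\ref{sub:slopes} we produce families of jets of large slope along a curve. In \S\ref{sub:break} we turn such a family into a surface on which the curve breaks.

\subsection*{Notation for this section}
\begin{center}
\begin{tabular}{rl}
$\eta_k$ & The sum $1+\frac12+\dots+\frac1k$.\\
$f:C\to X$ & Normalization of a curve $\Gamma$ of degree $h$.\\
$\rho:B\to C$ & Finite cover of degree $e$ (\S\ref{step:jet}).\\
$M$ & Line bundle of degree $d$ on $B$ (\S\ref{step:jet}).\\
$p:\Sigma\to B$ & Projective completion of $M$, with zero section $\sigma_0$ (\S\ref{step:jet}).\\
$B_j$ & The subscheme $(j+1)\sigma_0$ of $\Sigma$ (\S\ref{step:jet}).
\end{tabular}
\end{center}

\subsection{Jets of large slope}\label{sub:slopes}

In this subsection, $C$ is a smooth projective curve.

\begin{Lemma}\label{lem:harmonic}
Let $f:C\to X$ be a morphism and put $\kappa=-\deg f^*K$. Then
\[
\lim_{m\to\infty}\frac{\mu(f^*\cJ_m)}m=-\frac{\kappa\,\eta_k}{nk}.
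\]
\end{Lemma}
\begin{proof}
Take $nk$ variables $y_a$ with weights $j_a$, where each of the weights $1,\dots,k$ occurs $n$ times and $j_1=1$. We have $\mu(f^*\Omega_X)=-\kappa/n$. By Proposition \ref{prop:jets}, $\mu(f^*\cJ_m)$ is therefore $-\kappa/n$ times the average of $\sum_al_a$ over all monomials $\prod y_a^{l_a}$ of weight $m$.

Send such a monomial to the point $(j_al_a/m)_a$ of the standard simplex. Since $j_1=1$, we obtain exactly the points of the simplex whose last $nk-1$ coordinates lie in the lattice $\prod_{a\ge2}(j_a/m)\bZ$. These points equidistribute as $m\to\infty$, so the average of each coordinate tends to $1/(nk)$. The average of $\frac1m\sum_al_a$ thus tends to $\sum_a1/(nkj_a)=\eta_k/k$.
\end{proof}

\begin{Lemma}\label{lem:slope}
Let $\cA=\bigoplus_{m\ge0}\cA_m$ be a graded $\cO_C$-algebra which is locally a polynomial algebra in finitely many variables of positive weight, at least one of weight $1$. Suppose that $\mu(\cA_m)/m\to-s_0$. Then for every $s<s_0$ there are a finite morphism $\rho:B\to C$ of smooth projective curves, a line bundle $M$ on $B$ with $\deg M>s\deg\rho$, and a homomorphism of graded $\cO_B$-algebras
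\[
\alpha:\rho^*\cA\to\bigoplus_{m\ge0}M^{-m}
\]
which is nonzero in some positive degree.
\end{Lemma}
\begin{proof}
Increasing $s$, we may assume that it is rational. Choose a common multiple $m_0$ of the weights such that $\cA_{m_0}$ generates $\bigoplus_i\cA_{im_0}$. Let $\cO_P(1)$ be the corresponding relatively very ample line bundle on $P=\Proj_C\cA$. Put $\xi=c_1(\cO_P(1))/m_0$, and let $\zeta$ be the class of the fibre over a point $o\in C$.

We claim that $\xi+s\zeta$ is not nef. Suppose it is. Since $\xi+t\zeta$ is ample for large $t$, the class $\xi+s'\zeta$ is then ample for every rational $s'>s$. Serre vanishing and the Leray spectral sequence give $H^1(C,\cA_m(ms'o))=0$ for all large and divisible $m$. By Riemann--Roch, $\mu(\cA_m)+ms'\ge g(C)-1$. Hence $s'\ge s_0$ for all rational $s'>s$, which is false.

So there is a curve in $P$ on which $\xi+s\zeta$ is negative. It dominates $C$, because $\xi$ is relatively ample. Its geometric generic point lifts to a nonzero point of the affine cone $\Spec_C\cA$. We thus get a smooth finite cover $B$ of this curve, with projection $\rho:B\to C$, and a homomorphism of $\cO_B$-algebras $\alpha:\rho^*\cA\to\bC(B)$ which is nonzero in some positive degree.

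For $v\in B$, choose local generators $y_a$ of $\cA$ near $\rho(v)$, of weights $j_a$, and put
\[
\nu_v=\min_a\frac{\operatorname{ord}_v\alpha(y_a)}{j_a}\in\frac1{m_0}\bZ.
\]
This number does not depend on the generators, and it vanishes for all but finitely many $v$. Passing to a further cover of $B$, with ramification indices divisible by $m_0$ over those points, we may assume that all $\nu_v$ are integers. Put $M=\cO_B(\sum\nu_v\,v)$. Then $\alpha(\rho^*\cA_m)\subset M^{-m}$ for all $m$, with equality for $m=m_0$.

The quotient $M^{-m_0}$ of $\rho^*\cA_{m_0}$ agrees with the pullback of $\cO_P(1)$ at the generic point of $B$, and hence everywhere. Therefore $\deg M=-\xi\cdot B>s\,\zeta\cdot B=s\deg\rho$.
\end{proof}

\subsection{The breaking theorem}\label{sub:break}

\begin{Theorem}[Breaking a $K$-negative curve]\label{thm:break}
For every $\delta>0$ there are an integer $N\ge1$ and a real number $c>0$ with the following property. Let $\Gamma\subset X$ be a curve with $-K\cdot\Gamma\ge\delta\deg\Gamma$. Then there are a smooth projective surface $S$, a morphism $\varphi:S\to X$, a morphism $\pi:S\to B$ onto a smooth curve with general fibre $F\simeq\bP^1$, a section $\sigma$ of $\pi$, and an effective $\bQ$-divisor $\Delta$ on $S$, such that:
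\begin{enumerate}[\normalfont(i)]
\item $\varphi_*\sigma=e\Gamma$ and $\Delta\cdot F=1/e$ for some integer $e\ge1$;
\item $1\le\deg\varphi_*F\le N$;
\item $\Gamma\approx a\,\varphi_*F+\varphi_*\Delta$ for some rational number $a\ge c\deg\Gamma$.
\end{enumerate}
\end{Theorem}

The proof occupies the rest of the section and has five steps.

\subsubsection{Choice of constants}

For $k\ge1$, put $c_0=\delta\eta_k/(2nk)$ and $N=\lceil4/c_0\rceil$. Since $\eta_k\to\infty$, we have $N/k\to0$. Fix $k$ so large that
\begin{equation}\label{eq:k}
k\ge qN\ge2N,
\end{equation}
and put $c=c_0/4$. These choices do not depend on $\Gamma$. Let $f:C\to X$ be the normalization of $\Gamma$, and let $h=\deg\Gamma$.

\subsubsection{A map from an infinitesimal neighborhood}\label{step:jet}

By Lemma \ref{lem:harmonic}, we may apply Lemma \ref{lem:slope} to $\cA=f^*\cJ$ with $s=c_0h$. We obtain $\rho:B\to C$ of degree $e$, a line bundle $M$ of degree $d>c_0he$, and a homomorphism $\alpha$. In particular,
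\begin{equation}\label{eq:eh}
eh<Nd/4.
\end{equation}

Let $p:\Sigma\to B$ be the $\bP^1$-bundle obtained by adding a section at infinity $\sigma_\infty$ to $\Spec_B\bigoplus_{j\ge0}M^{-j}$. Its zero section $\sigma_0$ satisfies $\sigma_0^2=d$. We identify $\sigma_0$ with $B$ and write $B_j=(j+1)\sigma_0$, so that $p_*\cO_{B_j}=\bigoplus_{i=0}^jM^{-i}$.

The ring homomorphism $z\mapsto\sum_{j=0}^k\alpha(z^{(j)})$ defines a morphism
\[
\gamma:B_k\to X
\]
extending $f\circ\rho$. Since $\alpha$ is nonzero in some positive degree and the $z^{(j)}$ generate $\cJ$, we have
\begin{equation}\label{eq:nonconstant}
\gamma\ne f\circ\rho\circ p|_{B_k}.
\end{equation}
Let $\cH=\gamma^*\cO_X(H)$. The homogeneous coordinates give sections $x_0,\dots,x_r$ which generate $\cH$.

\begin{Lemma}\label{lem:vanish}
Let $\mathcal N$ be a line bundle on $B_k$ with $\deg\mathcal N|_B<Nd$. A section of $\mathcal N$ that vanishes on $B_N$ is zero.
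\end{Lemma}
\begin{proof}
The kernel of $\mathcal N\to\mathcal N|_{B_N}$ has a filtration with graded pieces $\mathcal N|_B\otimes M^{-j}$, for $N<j\le k$. Each of these has negative degree.
\end{proof}

\subsubsection{Extension to a rational map}\label{step:pade}

The vector bundle $V=p_*(\cH^{-1}|_{B_N})$ has a filtration with graded pieces $\cH^{-1}|_B\otimes M^{-j}$, for $0\le j\le N$. By \eqref{eq:eh},
\[
\mu(V)=-eh-Nd/2>-3Nd/4.
\]
Apply Lemma \ref{lem:slope} on $B$ to the algebra $\Sym V^\vee$, for which $s_0=\mu(V)$, with $s=-3Nd/4$. Replace $B$ by the resulting cover, and pull back all the data. This multiplies $e$ and $d$ by the same factor, and it preserves \eqref{eq:eh} and \eqref{eq:nonconstant}. We now have a line bundle $A$ on $B$ with $\deg A<3Nd/4$ and a nonzero map $V^\vee\to A$. In other words, we have a nonzero section
\[
u\in H^0(B_N,\cH^{-1}\otimes p^*A),
\]
and
\begin{equation}\label{eq:A}
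eh+\deg A<Nd.
\end{equation}

Put $L=p^*A\otimes\cO_\Sigma(N\sigma_\infty)$, and identify $L$ with $p^*A$ away from $\sigma_\infty$. Restriction gives an isomorphism
\[
H^0(\Sigma,L)=\bigoplus_{j=0}^NH^0(B,A\otimes M^{-j})=H^0(B_N,p^*A).
\]
Let $P_i\in H^0(\Sigma,L)$ correspond to $ux_i$. The $P_i$ are not all zero, because the $x_i$ generate $\cH$.

The sections $P_ix_j-P_jx_i$ of $\cH\otimes p^*A$ on $B_k$ vanish on $B_N$. By \eqref{eq:A} and Lemma \ref{lem:vanish}, they vanish on $B_k$. The local quotients $P_i/x_i$ therefore glue to an extension of $u$ to $B_k$. We denote it again by $u$, so that
\begin{equation}\label{eq:pade}
P_i|_{B_k}=ux_i\qquad(0\le i\le r).
\end{equation}

Let $Q$ be a form of degree $q$ vanishing on $X$. By \eqref{eq:pade}, the section $Q(P_0,\dots,P_r)$ of $L^q$ vanishes on $B_k$. Its restriction to a fibre of $p$ has degree $qN$ and a zero of order $k+1>qN$. So this section is zero, and
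\[
[P_0:\dots:P_r]:\Sigma\dashrightarrow X
\]
is a rational map to $X$.

\subsubsection{A divisor of positive self-intersection}

The rational map may have base points on $\sigma_0$, so the strict transform of $\sigma_0$ on a resolution may have negative self-intersection. We correct it by adding curves that are contracted in $X$.

Let $\mathfrak b\subset\cO_\Sigma$ be the base ideal of $P_0,\dots,P_r$. Choose a composition of point blow-ups $\beta:S\to\Sigma$ such that
\[
\mathfrak b\,\cO_S=\cO_S(-E),\qquad\big(\mathfrak b+\cO_\Sigma(-B_k)\big)\cO_S=\cO_S(-E_0)
\]
for effective divisors $E,E_0$. The rational map becomes a morphism $\varphi:S\to X$ with $\varphi^*H\sim\beta^*L-E$. Put $\pi=p\circ\beta$, and let $\sigma$ be the strict transform of $\sigma_0$. The divisors
\[
D=(k+1)\beta^*\sigma_0-E_0\qquad\text{and}\qquad D_1=E-E_0
\]
are effective. Their ideals add up to $\cO_S$, so their supports are disjoint. Some $P_i$ vanishes to order at most $N$ along $\sigma_0$. Hence $D$ is the sum of $\ell\sigma$ and a $\beta$-exceptional divisor, where $k+1-N\le\ell\le k+1$.

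\begin{Lemma}\label{lem:agree}
The maps $\varphi$ and $f\circ\rho\circ\pi$ agree at every point of $\Supp D$. Consequently, $\varphi_*\sigma=e\Gamma$ and $\varphi_*D=\ell e\Gamma$.
\end{Lemma}
\begin{proof}
Let $y\in\Supp D$, so that $\beta(y)\in\sigma_0$. Near $\beta(y)$, trivialize the line bundles, choose an equation $w$ of $\sigma_0$, and lift $u$ and the $x_i$ to regular functions. By \eqref{eq:pade}, we have $P_i=ux_i+w^{k+1}v_i$ for regular functions $v_i$.

Since $y\notin\Supp D_1$, the divisors $E$ and $E_0$ have a common local equation $t$ at $y$. The function $w^{k+1}/t$ is an equation of $D$, so it vanishes at $y$. Each $P_i/t$ is regular and some $x_i$ is a unit, so $u/t$ is regular at $y$. Thus
\[
(P_i/t)(y)=(u/t)(y)\cdot x_i(\beta(y))\qquad(0\le i\le r).
\]
The left sides are homogeneous coordinates of $\varphi(y)$, and the numbers $x_i(\beta(y))$ are homogeneous coordinates of $f(\rho(\pi(y)))$. This proves the first assertion. The second follows, because $\pi$ contracts every $\beta$-exceptional curve.
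\end{proof}

We have $D\sim(k+1)\beta^*\sigma_0-\beta^*L+\varphi^*H+D_1$ and $D\cdot D_1=0$. The projection formula and Lemma \ref{lem:agree} give
\[
D^2=\ell\big((k+1)d-\deg A+eh\big).
\]
By \eqref{eq:A} and \eqref{eq:k}, we have $\deg A<kd/2$. Therefore
\begin{equation}\label{eq:square}
D^2>\ell(k+1)d/2\ge\ell^2d/2,\qquad D\cdot F=\ell.
\end{equation}

\subsubsection{Conclusion of the proof}

By \eqref{eq:square}, the $\bQ$-divisor $D-\frac{\ell d}4F$ has positive square and positive intersection with the nef divisor $F$. By Riemann--Roch, it is $\bQ$-linearly equivalent to an effective $\bQ$-divisor, which we write as $\ell e\Delta$. Then $\Delta\cdot F=1/e$, and (i) follows from Lemma \ref{lem:agree}. Pushing forward with Lemma \ref{lem:formal}(ii) and dividing by $\ell e$, we get
\[
\Gamma\approx\frac d{4e}\,\varphi_*F+\varphi_*\Delta.
\]
This gives (iii), because $d/(4e)>c_0h/4=ch$.

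For (ii), we have $\deg\varphi_*F\le\beta^*L\cdot F=N$. Suppose that $\deg\varphi_*F=0$. Then $\varphi$ contracts every fibre of $\pi$, so $\varphi=f\circ\rho\circ\pi$ by Lemma \ref{lem:agree}. Writing $\bar x_i=p^*(x_i|_B)$, we obtain $P_i\bar x_j=P_j\bar x_i$ on $\Sigma$. By \eqref{eq:pade},
\[
u\cdot(x_i\bar x_j-x_j\bar x_i)=0\quad\text{on }B_k.
\]
The section $u$ has order at most $N$ along $\sigma_0$. So $x_i\bar x_j-x_j\bar x_i$ has order at least $k+1-N\ge N+1$. Since $B_N$ has no embedded points, $x_i\bar x_j-x_j\bar x_i$ vanishes on $B_N$. It is a section of a line bundle of degree $2eh<Nd$ on $B$, so it is zero by Lemma \ref{lem:vanish}. As this holds for all $i,j$, it contradicts \eqref{eq:nonconstant}. This proves Theorem \ref{thm:break}.\qed

\begin{remark}
Theorem \ref{thm:break} shows in particular that some multiple of a non-rational $K$-negative curve is not isolated in the Chow variety. Hartshorne \cite{Ha70} asked whether a multiple of every curve with ample normal bundle moves; see \cite{Ot16}. Our argument says nothing about that question when $K\cdot\Gamma\ge0$.
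\end{remark}

\section{Deforming cycles to rational curves}\label{sec:cone}

We iterate Theorem \ref{thm:break} in \S\ref{sub:iterate} and prove Theorem \ref{intro:A}. In \S\ref{sub:absorb} we treat the case where the unbroken part tends to zero. Theorems \ref{intro:B} and \ref{intro:C} follow in \S\ref{sub:exact}.

\subsection*{Notation for this section}
\begin{center}
\begin{tabular}{rl}
$\lambda_0$ & A positive number such that $K+\lambda_0H$ is nef.\\
$W^+$ & Active part of a cycle $W$ (Definition \ref{def:sequence}).\\
$W_i$, $G_i$ & Unbroken and genus zero parts after $i$ steps (Definition \ref{def:sequence}).\\
$U$ & Intersection of the open sets $X_I$ (Notation \ref{not:U}).
\end{tabular}
\end{center}

\subsection{Iterated breaking}\label{sub:iterate}

Fix $\delta>0$, and let $N$ and $c$ be given by Theorem \ref{thm:break}. Call a curve $\Gamma$ \emph{active} if $-K\cdot\Gamma\ge\delta\deg\Gamma$. For each active curve, fix data as in Theorem \ref{thm:break}. Write $\Delta=\Delta^h+\Delta^v$, where the components of $\Delta^h$ dominate $B$ and those of $\Delta^v$ lie in fibres of $\pi$. All components of these fibres are rational.

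\begin{Definition}[Breaking sequence]\label{def:sequence}
For a cycle $W$, let $W^+$ be its part supported on active curves. The \emph{breaking sequence} of a cycle $Z$ starts with $W_0=Z$ and $G_0=0$. To pass from $(W_i,G_i)$ to $(W_{i+1},G_{i+1})$, replace each term $w\Gamma$ of $W_i^+$ by $w\,\varphi_*\Delta^h$, and add $w(a\,\varphi_*F+\varphi_*\Delta^v)$ to $G_i$.
\end{Definition}

Each $G_i$ has genus zero. Theorem \ref{thm:break} gives
\begin{equation}\label{eq:sequence}
Z\approx G_i+W_i,\qquad\deg W_{i+1}\le\deg W_i-c\deg W_i^+.
\end{equation}
Hence $\sum_i\deg W_i^+\le c^{-1}\deg Z$, and so
\begin{equation}\label{eq:active}
\deg W_i^+\to0.
\end{equation}

\begin{Theorem}[Cone theorem for deformation classes]\label{thm:A}
For every cycle $Z$ and every $\varepsilon>0$, we have $Z\approx R+\sum w_j\Gamma_j$. Here $R$ is a cycle whose components are rational curves of anticanonical degree between $1$ and $n+1$, and $\sum w_j\Gamma_j$ is a cycle with $\sum w_j\max\{0,-K\cdot\Gamma_j\}<\varepsilon$.
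\end{Theorem}
\begin{proof}
Choose $\delta$ with $\delta\deg Z<\varepsilon/2$, and form the breaking sequence of $Z$. If $W_i=\sum w_j\Gamma_j$, then
\[
\sum w_j\max\{0,-K\cdot\Gamma_j\}\le\delta\deg Z+\lambda_0\deg W_i^+.
\]
By \eqref{eq:active}, the right side is less than $\varepsilon$ for large $i$. Apply Proposition \ref{prop:mori} to $G_i$. Let $R$ be the part of the resulting cycle supported on $K$-negative curves. Add the remaining part to $W_i$, which does not change the left side above.
\end{proof}

\subsection{Absorbing the unbroken part}\label{sub:absorb}

\begin{notation}\label{not:U}
We use Notation \ref{not:types} with the integer $N$ of \S\ref{sub:iterate}. There are finitely many subsets $I$, so $U=\bigcap_IX_I$ is a dense open subset of $X$.
\end{notation}

For an active curve, the pushforwards of the fibres of $\pi$ form a family of nonzero connected genus zero cycles of degree at most $N$. They therefore lie in a single $T_i$, and we call $i$ the \emph{type} of the curve. Since the fibres are connected, the support of the pushforward of a fibre is its entire image in $X$.

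\begin{Lemma}[Absorption]\label{lem:absorb}
Let $\Phi$ be a fibre of $\theta_I$. There is an integer $\lambda\ge1$ such that the following hold for every cycle $W$ supported on $\Phi$ and every rational $t\ge\lambda\deg W$:
\begin{enumerate}[\normalfont(i)]
\item $W+t\tau_I$ is $\bQ$-deformation equivalent to a cycle of genus zero;
\item $W\preceq t\tau_I$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Both assertions are additive in $(W,t)$, and they remain true when $t$ increases. By Noetherian induction, it suffices to find, for each irreducible closed $Y\subset\Phi$ of positive dimension, a constant $\lambda$ that works for all curves in $Y$ meeting some dense open subset of $Y$.

Fix $x\in\Phi$. The chains of at most $2^n$ $I$-cycles starting at $x$, together with an end point, are parametrized by a projective scheme. By Theorem \ref{thm:quotient}, this scheme surjects onto $\Phi$. So the geometric generic point of $Y$ is joined to $x$ by a chain of rational curves, each a component of an $I$-cycle. Spreading out this chain, we obtain:
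\begin{enumerate}[(a)]
\item a smooth projective variety $Y'$ and morphisms $y_0,\dots,y_m:Y'\to X$, where $y_0$ is constant and $y_m$ is generically finite onto $Y$;
\item a dense open set $V\subset Y'$ and morphisms $g_j:\bP^1\times V\to X$, for $1\le j\le m$, with $g_j(0,v)=y_{j-1}(v)$ and $g_j(\infty,v)=y_j(v)$. Each $g_j(\cdot,v)$ is birational onto a component of an $I$-cycle.
\end{enumerate}
The map $g_j$ is given by sections of a line bundle $\cO(d_j)\boxtimes L_j$ on $\bP^1\times Y'$ with no common zero over $V$. Since $y_m^*H$ is big, there is an integer $b\ge1$ such that each $b\,y_m^*H-L_j$ is linearly equivalent to an effective divisor. Shrink $V$ so that it avoids these divisors, and choose a dense open set $Y^\circ\subset Y$ contained in $y_m(V)$.

Let $\Gamma\subset Y$ be a curve meeting $Y^\circ$. Choose a curve in $Y'$ that meets $V$ and maps onto $\Gamma$, and let $B$ be its normalization. Put $Z_j=(y_j)_*B$. Then $Z_0=0$, and $Z_m=e\Gamma$ for some $e\ge1$. Moreover $\deg L_j|_B\le be\deg\Gamma$.

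The map $g_j$ induces a rational map $\bP^1\times B\dashrightarrow X$. The fixed part of the linear system defining it is a sum of fibres over $B$. So its moving part has self-intersection at most
\[
t_j=2d_j\,be\deg\Gamma.
\]
Blowing up a base point lowers the self-intersection of the moving part by at least one, and this number stays non-negative. Hence at most $t_j$ blow-ups resolve the map.

On the resulting surface, the total transforms of $\{0\}\times B$ and $\{\infty\}\times B$ are linearly equivalent. Each is the sum of the strict transform and at most $t_j$ total transforms of exceptional curves. The total transform of an exceptional curve is bounded above by the fibre containing it. Let $F_j$ be the image in $X$ of a general fibre. By Lemma \ref{lem:formal}(ii), there are genus zero cycles $A_0,A_0',A_\infty,A_\infty'$ with
\[
Z_{j-1}+A_0\approx Z_j+A_\infty,\qquad A_0+A_0'\approx t_jF_j\approx A_\infty+A_\infty'.
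\]
By (b), we also have $F_j+A''\approx\tau_I$ for a genus zero cycle $A''$. It follows that
\[
Z_j+t_j\tau_I\approx Z_{j-1}+A_0+A_\infty'+t_jA''\qquad\text{and}\qquad Z_j\preceq Z_{j-1}+t_j\tau_I.
\]
Apply these relations for $j=m,\dots,1$ and divide by $e$. This proves (i) and (ii) for $\Gamma$, with $\lambda=2b\sum_jd_j$.
\end{proof}

\begin{Proposition}\label{prop:small}
Let $\Gamma$ be a curve meeting $U$ whose breaking sequence satisfies $\deg W_i\to0$. Then there are a subset $I$, a rational number $t>0$ and a genus zero cycle $G$ such that $\Gamma$ lies in a fibre of $\theta_I$ and $\Gamma\approx t\tau_I+G$.
\end{Proposition}
\begin{proof}
Let $I$ be the set of types of the active components of all the $W_i$. Since $I$ is finite, there is a rational $t>0$ such that, for all large $i$,
\begin{equation}\label{eq:reserve}
G_i\approx2t\tau_I+G_i'\quad\text{with $G_i'$ of genus zero.}
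\end{equation}

Embed $Y_I$ in a projective space. Then $\theta=\theta_I$ is given by a linear subsystem of $|D|$ without base points on $X_I$, for some divisor $D$ on $X$. If a curve $\Gamma'$ meets $X_I$, then $\theta$ induces a morphism from its normalization to projective space. Let $\deg_\theta\Gamma'$ be the degree of the pullback of $\cO(1)$, and extend $\deg_\theta$ linearly. If $\lambda_1H-D$ is nef, then
\begin{equation}\label{eq:degtheta}
0\le\deg_\theta\Gamma'\le D\cdot\Gamma'\le\lambda_1\deg\Gamma'.
\end{equation}

We claim that every component of $W_i$ meets $X_I$, and that $\deg_\theta W_i=\deg_\theta\Gamma$. This holds for $i=0$. Assume it for $i$, and let $\Gamma'$ be an active component of $W_i$, with its data $S,\varphi,\pi,\sigma,\Delta,e$. The image of a general fibre of $\pi$ is the support of an $I$-cycle through a point of $\Gamma'\cap X_I$. It therefore lies in a fibre of $\theta$. Hence $\theta\circ\varphi=\vartheta\circ\pi$ as rational maps, for a morphism $\vartheta$ from $B$ to projective space. Restricting to $\sigma$ shows that $\deg\vartheta^*\cO(1)=e\deg_\theta\Gamma'$. Every component of $\Delta^h$ meets the general fibre, so its image meets $X_I$, and
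\[
\deg_\theta(\varphi_*\Delta^h)=(\Delta\cdot F)\cdot e\deg_\theta\Gamma'=\deg_\theta\Gamma'.
\]
This proves the claim.

By the claim and \eqref{eq:degtheta}, we have $\deg_\theta\Gamma\le\lambda_1\deg W_i\to0$. So $\theta$ is constant on $\Gamma\cap X_I$. The fibres of $\theta$ are closed in $X$, so $\Gamma$ lies in a fibre $\Phi$. If an active component of some $W_i$ lies in $\Phi$, then so does the corresponding $\varphi(S)$, since it is covered by $I$-cycles meeting that component. By induction, all $W_i$ are supported on $\Phi$.

Take $\lambda$ from Lemma \ref{lem:absorb}, and choose $i$ so large that \eqref{eq:reserve} holds and $\lambda\deg W_i\le t$. By \eqref{eq:sequence},
\[
\Gamma\approx t\tau_I+G_i'+(W_i+t\tau_I).
\]
Lemma \ref{lem:absorb}(i) replaces the last summand by a cycle of genus zero.
\end{proof}

\subsection{Curves meeting $U$}\label{sub:exact}

Given $\varepsilon>0$, take $\delta=\varepsilon/2$, and let $U$ be the corresponding open set from Notation \ref{not:U}.

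\begin{Theorem}\label{thm:B}
There are finitely many rational curves $R_j$ with $0<-K\cdot R_j\le n+1$ such that every curve $\Gamma$ meeting $U$ satisfies $\Gamma\approx\sum a_jR_j+W$, where $a_j\in\bQ_{\ge0}$ and $W$ is a cycle with $(K+\varepsilon H)\cdot W\ge0$. If $-K-\varepsilon H$ is ample, then $W=0$.
\end{Theorem}
\begin{proof}
The rational curves $R$ with $-K\cdot R\le n+1$ and $(K+\varepsilon H)\cdot R<0$ have degree less than $(n+1)/\varepsilon$. So they fall into finitely many classes for $\approx$. Let the $R_j$ be representatives. By Proposition \ref{prop:mori}, every genus zero cycle has a decomposition of the required form.

Consider the breaking sequence of $\Gamma$. If $\deg W_i\to0$, then $\Gamma$ is equivalent to a genus zero cycle by Proposition \ref{prop:small}, and we are done. Otherwise $\deg W_i$ decreases to a positive limit. By \eqref{eq:active}, for large $i$ we then have
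\begin{equation}\label{eq:last}
(K+\varepsilon H)\cdot W_i\ge\delta\deg W_i-\lambda_0\deg W_i^+>0.
\end{equation}
It remains to decompose $G_i$ in the relation $\Gamma\approx G_i+W_i$. The last assertion holds because an ample class is positive on every nonzero cycle.
\end{proof}

\begin{Theorem}[Connectedness up to multiples]\label{thm:C}
Suppose that $X$ is Fano, and choose $\varepsilon>0$ so that $-K-\varepsilon H$ is ample. Let $Z,Z'$ be numerically equivalent cycles, all of whose components meet $U$. If $D\cdot Z>0$ for every nonzero effective divisor $D$, then $Z\approx Z'$.
\end{Theorem}
\begin{proof}
We first show that every cycle $E$ on $X$ satisfies $E\preceq mZ$ for large $m$. The inequality \eqref{eq:last} cannot hold here, so Proposition \ref{prop:small} applies to each component of $Z$. Let $I$ be the union of the resulting subsets. Then $t\tau_I\preceq Z$ for some rational $t>0$. Each component of $Z$ lies in one $I$-equivalence class and meets $X_I$, so it lies in a fibre of $\theta_I$.

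If $\dim Y_I>0$, then a member $D$ of the linear system defining $\theta_I$ is a nonzero effective divisor with $D\cdot Z=0$, contrary to the hypothesis. So $Y_I$ is a point. Then $X_I$ is proper, so $X_I=X$ is a fibre of $\theta_I$. Lemma \ref{lem:absorb}(ii) now gives $E\preceq mZ$ for large $m$. The same argument applies to $Z'$.

By Proposition \ref{prop:BS} and Lemma \ref{lem:formal}(iii), there is a cycle $E$ with $Z+E\approx Z'+E$. Applying this relation $m$ times gives $mZ+E\approx mZ'+E$. Choose $m$ so that $mZ\approx E+E_1$ and $mZ'\approx E+E_2$ for some cycles $E_1,E_2$. Then
\begin{align*}
2mZ&\approx mZ+E+E_1\approx mZ'+E+E_1\approx mZ'+mZ,\\
2mZ'&\approx mZ'+E+E_2\approx mZ+E+E_2\approx mZ+mZ'.
\end{align*}
Hence $Z\approx Z'$.
\end{proof}

\end{document}
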